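\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ob}{\bar\Omega}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Loss of uniqueness for 3D Euler]{Loss of uniqueness for the 3D Euler equation in borderline Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
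Bourgain and Li showed that the incompressible Euler equation does not propagate borderline Sobolev regularity. Their solutions are still unique. We prove that in three dimensions uniqueness fails too. Every smooth axisymmetric swirl-free datum with compactly supported vorticity has arbitrarily small perturbations in $W^{3/p+1,p}$, $3<p<\infty$, with bounded continuous vorticity, which admit a continuum of solutions on every short time interval. The building block is a classical finite energy solution of the unforced equation which blows up at a single point of space-time, and then continues \emph{as a classical solution} in a continuum of ways. The new mechanism is that a singular vortex configuration can compress itself into a regular one in both directions of time.
\end{abstract}

\maketitle

\section{Introduction}

We consider the incompressible Euler equation on $\R^3$ with no external force,
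\begin{align}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla\mathsf p=0,\qquad\nabla\cdot u=0 .
\end{align}
Write $x=(x_1,x_2,z)$, $r=\sqrt{x_1^2+x_2^2}$ and $x^\perp=(-x_2,x_1,0)$. Our flows are axisymmetric without swirl. Their vorticity is $\omega=g\,x^\perp$ for a scalar $g=g(t,r,z)$, and \eqref{euler} becomes
\begin{align*}
\partial_tg+u\cdot\nabla g=0,\qquad u=\B g:=\nabla\times(-\Delta)^{-1}(g\,x^\perp).
\end{align*}

Equation \eqref{euler} has a unique local solution for data in $C^{1,\alpha}\cap L^2$, or in $W^{s,p}$ with $s>3/p+1$; see \cite{MB,KP}. At the borderline $s=3/p+1$, Bourgain and Li \cite{BL} proved that the norm can become infinite instantaneously. Related results are in \cite{BL2,EJ,EM}. The solutions in \cite{BL} have bounded vorticity and are therefore unique by Yudovich's argument \cite{Yu}. For axisymmetric swirl-free data, Danchin \cite{Da} proved global existence and uniqueness when $\omega_0\in L^\infty\cap L^{3,1}$ and $\omega_0/r\in L^{3,1}$.

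Classical solutions are now known to blow up. Elgindi \cite{El} proved this for axisymmetric swirl-free $C^{1,\alpha}$ data, and C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a construction with infinitely many separated rings. The whole range $\alpha<1/3$ is treated in \cite{Sh,SWZZ,BC}, and smooth data without this symmetry in \cite{OA,ABuC}. These theorems concern the solution up to the singular time.

Non-uniqueness has been obtained in rougher classes. Convex integration reaches $C^{1/3-}$ \cite{Is}. Vishik \cite{Vi} treated the forced 2D equation with vorticity in $L^p$; see also \cite{CFMS}. The force was recently removed by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{H1,H2}; see \cite{H3} for Navier--Stokes. These works realize the scenario of Lorenz \cite{Lo}, in which an error travels from infinitely small scales to a fixed scale in finite time. Their data have unbounded vorticity and already contain arbitrarily fast instabilities. This leaves the following problem.

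\begin{ques}
Does a datum of borderline regularity determine the flow, at least for a short time? Does a classical solution determine the flow beyond its first singularity, if the continuation is required to be classical again?
\end{ques}

We answer both parts in the negative. Throughout, $\mathcal X$ is any one of the borderline spaces
\begin{align*}
W^{3/p+1,p}(\R^3)\quad\text{or}\quad B^{3/p+1}_{p,q}(\R^3),\qquad 3<p<\infty,\quad 2<q\le\infty .
\end{align*}

\begin{thm}[Branching of a classical solution]\label{thm1}
Let $2<s<5/2$ and $\epsilon>0$. There are $\alpha>0$ and weak solutions $u^\zeta$ of \eqref{euler} on $[-1,1]\times\R^3$, indexed by the points $\zeta$ of a disc, with the following properties.
\begin{enumerate}
\item Each $u^\zeta$ belongs to $C([-1,1];H^s)$, is axisymmetric without swirl, has compactly supported vorticity and conserves energy.
\item Each $u^\zeta$ is classical for $t\neq0$. More precisely,
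\begin{align*}
u^\zeta\in L^\infty_{loc}([-1,1]\setminus\{0\};C^{1,\alpha}),\qquad\sup_{t\ne0}|t|\,\|\nabla u^\zeta(t)\|_\infty<\infty .
\end{align*}
At $t=0$ the vorticity is unbounded, and it is smooth away from the origin.
\item All the $u^\zeta$ coincide for $t\le0$, and $\|u^\zeta(-1)\|_{\mathcal X}+\|\omega^\zeta(-1)\|_\infty<\epsilon$.
\item If $\zeta\ne\zeta'$, then $u^\zeta(t)\ne u^{\zeta'}(t)$ for every $0<t\le1$.
\end{enumerate}
\end{thm}

Gluing infinitely many such solutions makes the loss of uniqueness instantaneous.

\begin{thm}[Non-uniqueness in borderline spaces]\label{thm2}
Let $u_0^{(g)}$ be the velocity of an axisymmetric swirl-free vorticity $\omega_0^{(g)}\in C_c^\infty(\R^3)$. Let $2<s<5/2$ and $\epsilon>0$. There is an axisymmetric swirl-free datum $u_0$ such that:
\begin{enumerate}
\item Its vorticity $\omega_0$ is continuous, and $\|u_0-u_0^{(g)}\|_{\mathcal X}+\|\omega_0-\omega_0^{(g)}\|_\infty<\epsilon$.
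\item For every $0<T\le1$ there are $0<T'<T$ and a continuum of weak solutions of \eqref{euler} in $L^\infty([0,1];H^1)$ with datum $u_0$, whose restrictions to $[0,T']$ are distinct elements of $C([0,T'];H^s)$.
\end{enumerate}
\end{thm}

\begin{rem}
The regularity of the solutions is close to optimal. Uniqueness holds in $L^\infty_tH^{5/2}$ by Yudovich's argument. It also holds if $\|\nabla u(t)\|_\infty$ is integrable, and Theorem \ref{thm1} misses this by a logarithm. Since $H^s\subset C^{s-3/2}$, the branches are far above the Onsager exponent, so no energy condition selects one of them. Theorem \ref{thm2} also shows that bounded initial vorticity does not imply uniqueness in 3D.
\end{rem}

\begin{rem}
We do not treat data in $H^{5/2}$, nor the 2D borderline spaces. Compressing a ring towards the axis by a factor $D$ multiplies its borderline norm by about $D^{3/p-1}$, and this is why we need $p>3$. The datum in Theorem \ref{thm1} is not $C^\infty$, and it cannot be in this symmetry class.
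\end{rem}

We now outline the proofs. The flow is prescribed at the singular time $t=0$ as a sum of components at the scales $\Lambda^{-j}$. We call the even components \emph{layers} and the odd ones \emph{rings}.

\begin{itemize}
\item[Step 1.] Compression in both directions of time. Since $|\omega|=r|g|$, a flow which pushes everything towards the axis regularizes the vorticity. Solving backwards from a singular sum of separated components is the approach of \cite{CMZ}. In the known blow-up scenarios, however, the strain is linear in the vorticity, and it compresses in only one direction of time. Our layers produce no strain at first order. They deform slightly under their own flow, and the resulting second order strain is odd in $t$. With a suitable profile, component $j$ is compressed by an arbitrarily large power of its own rescaled time, for both signs of $t$.

\item[Step 2.] Unstable rings. Each ring is a thin torus whose cross section is an unstable planar vortex, as in \cite{ABC}. We use the two-layer vortex of \cite{CFMS}, whose second angular mode also drives \cite{H2}. The rings are much faster than the layers, but too thin to disturb Step 1.

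\item[Step 3.] The cascade. We keep finitely many components and tune the rings so that each stays nearly steady for a long time. A perturbation of the innermost ring is then passed outwards from ring to ring. This outward relay is the scheme of \cite{Ch,Co,H1,H2}. A topological preparation of the reference solution appears in \cite{H1}, and nearly equal growth rates of consecutive vortices appear in \cite{Co}. Here the signal is the quadrupole moment of a ring, and it has to cross the unsteady layers. Consecutive rings are almost resonant, so the linear phase of a ring outweighs everything it does afterwards.

\item[Step 4.] Gluing. The whole construction tolerates an arbitrary small exterior field. We can therefore place copies far apart, as in \cite{BL}, with singular times tending to $0$.
\end{itemize}

Section 2 fixes notation. Step 1 occupies Sections 3 and 4, and Steps 2 and 3 are carried out in Sections 5 and 6. Both theorems are proved in Section 7.

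\section{Notation and preliminaries}

Functions and vector fields on $\R^3$ are axisymmetric, and velocities have no swirl. An \emph{exterior field} on a ball centered on the axis is a bounded velocity $v(t,x)$, piecewise continuous in $t$, with $\nabla\cdot v=0$ and $\nabla\times v=0$ in the ball. We study
\begin{align}\label{ext}
\partial_tg+u\cdot\nabla g=0,\qquad u=\B g+v .
\end{align}
For data in $C_c^\infty$ we have $|\omega|\le r\|g(0)\|_\infty$. By the standard theory \cite{MB}, the solution therefore stays smooth in $x$, and depends continuously on the datum and on $v$, as long as its support stays in a compact part of the ball.

If $g$ is supported in $\{r\le R\}$, then
\begin{align}\label{sup}
\|\B g\|_\infty\lesssim\min\bigl\{R^2\|g\|_\infty,\ (R\|g\|_\infty\|g\|_1)^{1/2}\bigr\}.
\end{align}
The first bound follows by integrating $|x-y|^{-2}$ over a cylinder, and the second from \cite[Proposition 2.3]{GS}. At a point $Z$ of the axis, the Biot--Savart law gives $(\B g)^z(Z)=\frac1{4\pi}\int r^2|y-Z|^{-3}g\,dy$ and
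\begin{align}\label{strain}
\nabla\B g(Z)=S\diag(-1,-1,2),\quad S=\frac3{8\pi}\int\Gamma(y-Z)g(y)\,dy,\quad\Gamma(x)=\frac{r^2z}{|x|^5}.
\end{align}
Averaging the Biot--Savart kernel over rotations of $y$ gives a kernel which vanishes when $y$ is on the axis. So we can write
\begin{align}\label{far}
\B g(x)=\int r(y)^2\,\mathsf k(x,y)g(y)\,dy,\qquad\partial_{y_3}\mathsf k(x,0)=H(x):=-\frac1{8\pi}\nabla\partial_z^2\frac1{|x|},
\end{align}
where $\mathsf k$ is homogeneous of degree $-3$, axisymmetric in $y$, and smooth for $|y|<|x|$. For $w=\B g$ we have $\omega\times w=\nabla\cdot(w\otimes w)-\nabla|w|^2/2$. Testing with $(0,0,1)$ and $(x_1,x_2,-2z)$ gives
\begin{align}\label{mom}
\int g\,w\cdot\nabla r^2\,dx=0,\qquad\int g\,w\cdot\nabla(r^2z)\,dx=\int\bigl(2(w^z)^2-(w^r)^2\bigr)dx .
\end{align}

In the coordinates $X=(z,r^2/2)$ we have $dx=2\pi\,dX$. The field $\B g$ becomes $\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$, where $(2X_2)^{-1}\partial_1^2\psi+\partial_2^2\psi=g$ and $\psi=0$ on $X_2=0$. The Green function of this problem is a combination of complete elliptic integrals (see \cite{GS}). Their classical expansions give, near the diagonal,
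\begin{align}\label{green}
\mathcal G(X,X')=\sqrt{rr'}\bigl(h_1(d)\log d+h_2(d)\bigr),\qquad d=\frac{(r-r')^2+(z-z')^2}{rr'},
\end{align}
with $h_1,h_2$ analytic near $0$ and $h_1(0)=\frac1{4\pi}$.

The parameters are chosen in this order: a small absolute constant $\delta$; an exponent $\gamma\ge8$ and a profile $Q$; a small $\eta\le1/10$; a large $\Lambda$; a large odd integer $j_0$; a small $\beta_0$. We put
\begin{gather*}
m=1+\eta,\quad\ell_j=\Lambda^{-j},\quad\nu_j=m^{j/2},\quad\beta=\Lambda^{-\eta/10},\quad\sigma=\beta^6,\\
A_j=\sqrt\eta\,\nu_j\quad(j\text{ even}),\qquad A_j=\nu_j/\beta\quad(j\text{ odd}).
\end{gather*}
No constant depends on the number $N$ of components. We write $a_\pm=\max(\pm a,0)$ and $F_a=\diag(e^{-a},e^{-a},e^{2a})$.

\section{Local construction: compression in both directions of time}

For a profile $Q$, let $V_a[Q]=F_a^{-1}\B(Q\circ F_a^{-1})\circ F_a$. This is the velocity of the compressed profile, seen in the uncompressed coordinates. By \eqref{sup}, if $Q$ is supported in $\{r\le3\}$, then
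\begin{align}\label{Va}
\|V_a[Q]\|_\infty\lesssim e^{-a}\|Q\|_\infty,\qquad a\ge-1 .
\end{align}
The second order strain is governed by
\begin{align*}
\Xi(a,a')=\frac3{8\pi}\int\nabla(\Gamma\circ F_a)(y)\cdot\bigl(V_{a'}[Q](y)-V_{a'}[Q](0)\bigr)Q(y)\,dy .
\end{align*}

\begin{lem}[The layer]\label{layer}
Let $R,\delta_0>0$. There are $Q\in C_c^\infty(\{1<r<2,\ z\ne0\})$, even in $z$, and a function $0<\Xi_0\le1$ with $\Xi_0\ge\frac12$ on $[-1,R]$ and $\Xi_0(a)\lesssim_Re^{-a}$, such that
\begin{align*}
|\Xi(a,a')-\Xi_0(a)e^{-4a'}|\le\delta_0e^{-a-a'}\qquad\text{for all }a,a'\ge-1 .
\end{align*}
\end{lem}

\begin{proof}
We use the coordinates $X$, in which $F_a=\diag(e^{2a},e^{-2a})$. Take $Q=\partial_2^2\varphi$ with $\varphi=n^{-1}\chi(X)\sin(nX_2)$. Here $\chi\in C_c^\infty(\{1<r<2,\ z\neq0\})$ is even in $z$, and $n$ is large. On $\supp\chi$ the function $\Gamma_a=\Gamma\circ F_a$ and its derivatives are $O(e^{-10a})$.

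We have $V_{a'}[Q]=e^{-4a'}\nabla^\perp(\varphi+\psi)$, where
\begin{align*}
e^{-6a'}(2X_2)^{-1}\partial_1^2\psi+\partial_2^2\psi=-e^{-6a'}(2X_2)^{-1}\partial_1^2\varphi .
\end{align*}
Write $(2X_2)^{-1}\partial_1^2\varphi=\partial_2\varphi_1+\varphi_2$, with $\varphi_1,\varphi_2=O(n^{-2})$ supported in $\supp\chi$. Testing with $\psi$ and using $\psi|_{X_2=0}=0$, we get $\|\nabla\psi\|_{L^2(\supp\chi)}\lesssim n^{-2}$, uniformly for $a'\ge-1$. Since $Q=O(n)$, the contribution of $\psi$ to $\Xi$ is $O(n^{-1}e^{-10a-4a'})$. The same bound holds for the term with $V_{a'}[Q](0)$, after two integrations by parts in each of its factors. Next,
\begin{align*}
\int\nabla\Gamma_a\cdot\nabla^\perp\varphi\;\partial_2^2\varphi\,dX=\int\bigl(\partial_1\partial_2\Gamma_a\,(\partial_2\varphi)^2-\partial_2^2\Gamma_a\,\partial_1\varphi\,\partial_2\varphi\bigr)dX .
\end{align*}
As $\Gamma=\frac r3\partial_r\partial_z|x|^{-1}$, we have $\partial_1\partial_2\Gamma=-\frac13\partial_z^4|x|^{-1}$. Hence
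\begin{align}\label{Xi}
\Xi(a,a')=-\frac{e^{-4a'}}8\int\chi^2\,(\partial_z^4|x|^{-1})\circ F_a\,dX+O(n^{-1}e^{-10a-4a'}).
\end{align}

It remains to choose $\chi$. Fix $0\ne\phi\in C_c^\infty((1,2))$ and put
\begin{align*}
J(h)=-\frac18\int\phi(r)^2(1-e^{-z^2/h^2})\,\partial_z^4|x|^{-1}dX=\frac18\int\phi(r)^2e^{-z^2/h^2}\partial_z^4|x|^{-1}dX .
\end{align*}
Both $e^{-z^2/h^2}$ and $|x|^{-1}$ have positive Fourier transforms in $z$, so $J>0$. The two formulas also give $J(h)\lesssim\min(h^{-2},h)$. Thus $k(a)=e^{2a}J(e^{3a})$ satisfies $0<k\lesssim e^{-4|a|}$, and we normalize $\phi$ so that $\int k=1$. For
\begin{align*}
\chi_0^2=\phi(r)^2\int_{-R'}^{R'}e^{-2b}\bigl(1-\exp(-e^{6b}z^2)\bigr)db ,
\end{align*}
homogeneity shows that the main term of \eqref{Xi} is $e^{-4a'}\Xi_0(a)$, where $\Xi_0(a)=\int_{-R'}^{R'}k(a-b)\,db$. This function has the required properties if $R'$ is large.

Finally let $\chi$ be $\chi_0$ times an even cutoff in $C_c^\infty(\{z\ne0\})$, with values in $[0,1]$ and equal to $1$ for $h_0\le|z|\le1/h_0$. We have $\chi_0^2\lesssim\min(1,z^2)$ and $|(\partial_z^4|x|^{-1})\circ F_a|\lesssim e^{5a}(1+e^{3a}|z|)^{-5}\le e^{-a}z^{-2}$. So the cutoff changes the integral in \eqref{Xi} by $O(h_0e^{-a})$. Take $h_0$ small and then $n$ large.
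\end{proof}

We call a solution of \eqref{ext} \emph{admissible} if $v$ is an exterior field on $B(0,\Lambda)$ with $|v|\le\beta$, and
\begin{align}\label{data}
g(0)=\sum_{j=0}^Ng_j(0),\qquad g_j(0,x)=A_j\ell_j^{-1}Q_j(x/\ell_j).
\end{align}
Here $Q_j=Q$ for even $j$. For odd $j$, $Q_j$ is any smooth function with $|Q_j|\le2$ supported in $\{|X-(1,\frac12)|\le2\sigma\}$.

Let $g_j$ be transported by $u$, and put $u_j=\B g_j$ and $\omega_j=g_jx^\perp$. We also set $u_{-1}=v$. Let $Z(t)$ be the trajectory of the origin, which stays on the axis. Define
\begin{gather*}
\nabla u_j(t,Z(t))=S_j(t)\diag(-1,-1,2),\qquad a_j(t)=\sum_{-1\le i<j}\int_0^tS_i ,\\
D_j=e^{a_j},\qquad w_j=\ell_j/D_j,\qquad\tau_j=\nu_j|t| .
\end{gather*}
In this section and the next, implied constants may depend on $\gamma$, $Q$ and the exponents $s,p,q$. They do not depend on $j$, $\eta$ or $\Lambda$ unless we say so.

\begin{prop}[Two-sided compression]\label{comp}
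Let $\gamma\ge8$. There are a profile $Q$ and a compact set $\Sigma\subset\{\frac12\le r\le3\}$ with the following property. If $\eta$ is small and $\Lambda\ge\Lambda(\eta)$, then every admissible solution exists for $|t|\le1$, and
\begin{align}\label{comp1}
\supp g_j(t)\subset Z+\ell_jF_{a_j}\Sigma,\qquad D_j\gtrsim(1+\tau_j)^\gamma,\qquad\Bigl|\int_0^t|S_j|\Bigr|\le1 .
\end{align}
Moreover $\int_0^t(a_j')_-\le\frac1{10}(1+\log_+\tau_j)$ for $t\ge0$.
\end{prop}

\begin{proof}
Put $c_0=e^{-120}$, $T_\gamma=1+8\gamma/c_0$ and $I_*=3T_8$. Take $Q$ from Lemma \ref{layer}, with $R=3(e^4I_*+1)T_\gamma$ and with $\delta_0$ small depending on $\gamma$. Let $\Sigma$ be a small closed neighborhood of $\supp Q\cup\{r=|z|=1\}$ which avoids $z=0$. The function $g(-t,r,-z)$ solves \eqref{ext} with a reflected exterior field, and $Q$ and $\Sigma$ are even in $z$. So the argument below, written for $t\ge0$, also covers $t\le0$.

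We assume on $[0,t]$, for all $j$, the inclusion in \eqref{comp1} and the bounds
\begin{align}\label{boot}
a_j\ge-1,\qquad\int_0^t|S_j|\le1,\qquad\nu_j\int_0^tD_j^{-1/4}\le I_* .
\end{align}
We shall improve all of them, and the proposition then follows by continuity.

\texttt{Step 1}. Interaction of the components. By \eqref{sup},
\begin{align}\label{uj}
\|u_j\|_\infty\lesssim\mu_jw_j,\qquad\mu_j=\nu_jD_j^{-1/2}\cdot\begin{cases}\sqrt\eta,&j\text{ even},\\ \beta,&j\text{ odd}.\end{cases}
\end{align}
For a ring, we combine here the two bounds $A_jD_j^{-1}w_j$ and $A_j\sigma D_j^{1/2}w_j$ with weights $\frac23$ and $\frac13$. In particular $|Z|\le1$. Since $u_i$ is harmonic for $r<w_i/2$, we have $|\nabla^ku_i|\lesssim\mu_iw_i^{1-k}$ for $r\le w_i/4$. For $i=-1$ the same holds on $B(0,\Lambda/2)$.

Let $i<j$. Then $w_j/w_i\le(e/\Lambda)^{j-i}$. On the convex hull of $Z+\ell_jF_{a_j}\Sigma$ we get
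\begin{align*}
|\nabla u_i-\nabla u_i(Z)|\lesssim\mu_i\min\{1,\ell_jD_j^2/w_i\}\lesssim\mu_iD_i^{1/4}(e^2/\Lambda)^{(j-i)/12}.
\end{align*}
If $i>j$, then $\|u_i\|_\infty\lesssim\mu_i(e/\Lambda)^{i-j}w_j$, and $u_i$ is harmonic for $r>w_j/4$. Put
\begin{align*}
R_j=\sum_{i\ne j}\nu_iD_i^{-1/4}(e^2/\Lambda)^{|i-j|/12},\qquad\text{so that}\quad\int_0^tR_j\lesssim\Lambda^{-1/12}.
\end{align*}
We have shown that
\begin{align}\label{grad}
\nabla(u-u_j)=a_j'\diag(-1,-1,2)+O(R_j)\quad\text{on }Z+\ell_jF_{a_j}\Sigma .
\end{align}
Now use the variable $y$ given by $x=Z+\ell_jF_{a_j}y$, and let $\hat g_j(t,y)=\ell_jA_j^{-1}g_j(t,x)$. On $\Sigma$ this function is transported by
\begin{align*}
U_j=A_j\bigl(V_{a_j}[\hat g_j](y)-V_{a_j}[\hat g_j](0)\bigr)+O(R_j).
\end{align*}
For the terms $i<j$, the vertical error is obtained by integrating the gradient bound from $Z$. The radial error is obtained by integrating it from the axis, where radial velocities vanish.

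By \eqref{uj}, $|U_j|\lesssim\mu_j+R_j$. So the displacement $\xi_j(t,y)$ of a particle starting at $y\in\supp Q_j$ is $O(\sqrt\eta)$. This improves the inclusion in \eqref{comp1}.

\texttt{Step 2}. The strain of a layer. Let $j$ be even. Below, $o(\cdot)$ refers to $\eta\to0$ with $\Lambda\ge\Lambda(\eta)$. From $(\partial_t+U_j\cdot\nabla)(\hat g_j-Q)=-U_j\cdot\nabla Q$ we get $\|\hat g_j-Q\|_\infty\lesssim\sqrt\eta$. By \eqref{Va}, the functions $e^{a/4}V_a[Q]$, $a\ge-1$, are equicontinuous on $\Sigma$. Together with \eqref{Va} and \eqref{boot}, this gives
\begin{align*}
\xi_j(t,y)=A_j\int_0^t\bigl(V_{a_j}[Q](y)-V_{a_j}[Q](0)\bigr)dt'+o(\sqrt\eta).
\end{align*}
By \eqref{strain}, $S_j=\frac3{8\pi}A_j\int\Gamma(F_{a_j}(y+\xi_j))Q(y)\,dy$. We expand in $\xi_j$. The term of order zero vanishes, because $\Gamma$ is odd in $z$ and $Q$ is even. Therefore
\begin{align*}
S_j(t)=A_j^2\int_0^t\Xi(a_j(t),a_j(t'))\,dt'+o(\eta)\,\nu_jD_j^{-10}.
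\end{align*}
For odd $j$ we only use $|S_j|\lesssim\mu_j$. By Lemma \ref{layer}, for all $j\ge-1$,
\begin{align}\label{Sj}
S_j=\eta\nu_j\bigl(1_{j\text{ even}}\,\Xi_0(a_j)B_j+\theta_j\bigr),\quad B_j=\nu_j\int_0^tD_j^{-4},\quad|\theta_j|\le\delta_1D_j^{-1/4}.
\end{align}
Here $\delta_1$ is as small as we wish in terms of $\gamma$, by the choice of $\delta_0$, $\eta$ and $\Lambda$.

\texttt{Step 3}. Summation. By \eqref{boot}, $B_j\le e^4\min(\tau_j,I_*)$. Since $\Xi_0(a)\lesssim e^{-a}$, \eqref{Sj} gives $\int_0^t|S_j|\lesssim\eta$. Also, for small $\delta_1$,
\begin{align}\label{neg}
\sum_{i<j}\int_0^t\eta\nu_i|\theta_i|\le\delta_1\sum_{i<j}\eta\min(2\tau_i,I_*)\le\frac1{10}\Bigl(1+\log_+\frac{\tau_j}{T_\gamma}\Bigr).
\end{align}
The main term in \eqref{Sj} is nonnegative, so this proves the bound on $(a_j')_-$.

We have $\sum_{i<j}\eta\tau_i\le3\tau_j$ and $\sum_{i<j}\eta\tau_i^2\le\tau_j^2$. Hence $a_j\le30$ for $\tau_j\le1$, and $a_j\le R$ for $\tau_j\le T_\gamma$. The first bound gives $B_j\ge c_0$ for $\tau_j\ge1$. The second gives $\Xi_0(a_j)\ge\frac12$ for $\tau_j\le T_\gamma$.

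Consequently, for each even $i$ with $\tau_i\ge T_\gamma$, the main term of \eqref{Sj} contributes at least $4\gamma\eta$ to $\int_0^tS_i$. Since $\tau_0\le1$, there are at least $\eta^{-1}\log_+(\tau_j/T_\gamma)-2$ such indices $i<j$. With \eqref{neg} we obtain
\begin{align*}
a_j\ge\gamma\log_+(\tau_j/T_\gamma)-\tfrac12 .
\end{align*}
The same argument applies with $8$ in place of $\gamma$. It gives $\nu_j\int_0^tD_j^{-1/4}\le2e^{1/8}T_8<I_*$. All the assumptions are improved.
\end{proof}

\section{Regularity of the compressed solutions}

\begin{lem}\label{reg}
Admissible solutions satisfy, for $|t|\le1$ and $1\le s\le3$,
\begin{gather*}
\|\omega_j\|_\infty\lesssim A_jD_j^{-1},\qquad\|\nabla\omega_j\|_\infty\lesssim A_j(1+\tau_j)\ell_j^{-1},\\
\|\nabla u_j\|_\infty\lesssim A_j(1+\tau_j)^{-3},\qquad\|u_j\|_{H^s}\lesssim A_jC_0^j\ell_j^{5/2-s}.
\end{gather*}
Here $C_0$ is absolute. For odd $j$ the implied constants may depend on $\eta$ and $\Lambda$. For fixed $j$, all spatial derivatives of $g_j$ are bounded in terms of those of $Q_j$, uniformly in $N$.
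\end{lem}

\begin{proof}
Let $t\ge0$. The first bound follows from \eqref{comp1}. Put $y=\log(e+\ell_jw_jA_j^{-1}\|\nabla g_j\|_\infty)$. The support of $\omega_j$ has diameter $O(w_jD_j^3)$. So the logarithmic estimate for singular integrals gives
\begin{align*}
\|\nabla u_j\|_\infty\lesssim A_jD_j^{-1}(y+|a_j|)\lesssim A_jD_j^{-1/2}y .
\end{align*}
By \eqref{grad}, $y'\le3(a_j')_-+CR_j+CA_jD_j^{-1/2}y$. For a layer, $\int_0^tCA_jD_j^{-1/2}\le\log2$. For a ring this integral is bounded in terms of $\beta$, and its part over $\tau_j\ge\tau_*(\beta)$ is at most $\log2$. In both cases Gronwall's inequality and Proposition \ref{comp} give $y\le C+\log_+\tau_j$. The second and third bounds follow.

Next, $\int_0^t\|\nabla u\|_{L^\infty(\supp g_j)}\le2j+C$. By Step 1 above, $|\nabla^2(u-u_j)|\lesssim\nu_j/w_j$ on $\supp g_j$. This set has volume $O(\ell_j^3)$, and $\nu_j,D_j\le e^{j+1}$. We insert these bounds into
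\begin{align*}
\tfrac d{dt}\|\nabla^2g_j\|_2\le C\|\nabla u\|_{L^\infty(\supp g_j)}\|\nabla^2g_j\|_2+C\|\nabla^2u\|_{L^2(\supp g_j)}\|\nabla g_j\|_\infty ,
\end{align*}
where $C$ is absolute, and obtain $\|\nabla^2\omega_j\|_2\lesssim A_jC_0^j\ell_j^{-1/2}$. Interpolating with $\|u_j\|_2\lesssim\|\omega_j\|_{6/5}\lesssim A_j\ell_j^{5/2}$ gives the fourth bound. The last assertion follows from the usual higher order energy estimates, since $u-u_j$ is bounded and harmonic within distance $w_j/4$ of $\supp g_j$.
\end{proof}

\begin{cor}\label{small}
Let $2<s<5/2$ and $\epsilon,t_0>0$. Choose $\gamma$ large depending on $\mathcal X$, then $\eta$ small, then $\Lambda$ and $j_0$ large. There is $\alpha>0$ such that all admissible solutions with $Q_j=0$ for odd $j<j_0$ satisfy the following, uniformly.
\begin{enumerate}
\item $\sum_j\sup_t\bigl(\|u_j\|_{H^s}+(\|g_j\|_\infty\|g_j\|_1)^{1/2}\bigr)<\epsilon$, and the series converges geometrically.
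\item $\|\B g(t)\|_{\mathcal X}+\|\omega(t)\|_\infty<\epsilon$ for $|t|\ge t_0$.
\item $|t|\,\|\nabla\B g(t)\|_\infty$ is bounded, and $\|\omega(t)\|_{C^\alpha}$ is locally bounded for $t\ne0$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Lemma \ref{reg} and $(\|g_j\|_\infty\|g_j\|_1)^{1/2}\lesssim A_j\ell_j^{1/2}$. The layers contribute $O(\sqrt\eta)$, and the rings contribute the tail of a convergent series.

For (3), note that $\sum_j\nu_j(1+\nu_j|t|)^{-3}\lesssim_\eta|t|^{-1}$. If $\alpha\le\frac12$, then $\|\omega_j\|_{C^\alpha}\lesssim A_j(1+\tau_j)^{-3}\Lambda^{\alpha j}$. This is summable for $t\neq0$ when $\Lambda^\alpha\le m^{1/2}$.

For (2), recall that $B^{3/p_1+1}_{p_1,p}\subset W^{3/p+1,p}$ when $p_1<p$ \cite{Fr}. So we may assume $\mathcal X=B^{3/p+1}_{p,q}$ with $2<q<\infty$. Take $\gamma\geq8$ with $\gamma(1-3/p)\ge3$. The frequencies $M_j=D_j(1+\tau_j)/\ell_j$ are lacunary. By Lemma \ref{reg}, the Littlewood--Paley pieces satisfy
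\begin{align*}
M^{3/p}\|P_M\omega_j\|_p\lesssim A_j(1+\tau_j)^{-2}\min\bigl\{(M/M_j)^{3/p},(M/M_j)^{3/p-1}\bigr\}.
\end{align*}
Thus $\|\omega\|_{\dot B^{3/p}_{p,q}}+\|\omega\|_\infty$ is bounded by the $\ell^q$ norm of $A_j(1+\tau_j)^{-2}$. The layers contribute $O(\eta^{1/2-1/q}t_0^{-2})$, and the rings contribute a quantity that tends to $0$ as $j_0\to\infty$. Finally $\|\B g\|_p$ is controlled by (1).
\end{proof}

\section{Unstable vortex rings}

Let $\cK=\nabla^\perp\Delta^{-1}$ be the planar Biot--Savart operator in the variable $Y\in\R^2$. Let $B_R$ be the disc of radius $R$, and let $L^2_0$ be the space of mean zero $L^2$ functions supported in $\overline{B_2}$. For a radial vortex $\Ob$ put
\begin{align*}
L\rho=-\cK\Ob\cdot\nabla\rho-\cK\rho\cdot\nabla\Ob .
\end{align*}
Instability of the vortex below is proved in \cite{CFMS}. We need more precise information, so we give a proof.

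\begin{lem}\label{vortex}
There is a radial $\Ob\in C_c^\infty(B_1)$ with mean zero and $|\Ob|\le1$ such that, on $L^2_0$:
\begin{enumerate}
\item For each $\kappa>0$, the spectrum of $L$ with real part $\ge\kappa$ consists of finitely many eigenvalues of finite multiplicity. The generalized eigenfunctions lie in $C_c^\infty(B_1)$ and have vanishing first moments. The corresponding spectral projection satisfies $\|e^{\tau L}(1-\Pi_\kappa)\|\lesssim_\kappa e^{\kappa\tau}$ and $\|e^{-\tau L}\Pi_\kappa\|\lesssim_\kappa1$ for $\tau\ge0$.
\item The eigenvalues of largest real part are a pair $\lambda\ne\bar\lambda$ of algebraically simple eigenvalues, and $\lambda_0=\Re\lambda>0$.
\item Let $Lf=\lambda f$, and write the projection of a real $\rho$ onto this pair as $\Re(\fp(\rho)f)$. Then $\int Y_1Y_2f\ne0$, and $\fp(MY\cdot\nabla\Ob)\ne0$ for every real symmetric traceless matrix $M\neq0$.
\end{enumerate}
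\end{lem}

\begin{proof}
Let $\Ob$ be the mollification of $\frac321_{B_{1/2}}-\frac121_{B_{\sqrt3/2}}$ by a radially decreasing kernel of small width $h$. Write $\cK\Ob=w(|Y|)Y^\perp$. The operator $L$ is a compact perturbation of a skew-adjoint one, so its essential growth bound is zero. This gives the spectral statements in (1); see \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}.

The operator $L$ preserves angular modes and annihilates radial functions. In polar coordinates $(R,\theta)$, a generalized eigenfunction in mode $n\ge1$ with eigenvalue off the imaginary axis has the form $R^{-1}\Ob'(R)\xi(R)e^{in\theta}$. The eigenvalue equation shows that $\xi$ is smooth. On such functions $L$ acts as $-inT_n$, where
\begin{align*}
T_n\xi(R)=w(R)\xi(R)+\frac1{2n}\int\min\Bigl(\frac R{R'},\frac{R'}R\Bigr)^n\xi(R')\Ob'(R')\,dR' .
\end{align*}
Negative modes are obtained by conjugation. The first moments vanish because $\int YL\rho=0$, by the antisymmetry of $\cK$.

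Regard $T_n$ as an operator on $L^2(|\Ob'|dR)$. This space splits into two parts, one for each transition annulus, and $\Ob'$ has one sign on each annulus. So the diagonal blocks of $T_n$ are self-adjoint. The other two blocks have norm $O((2/3)^n/n)$. Hence the eigenvalues of $L$ in mode $n$ have real part $O((2/3)^n)$, uniformly in $h$.

Now parametrize each annulus by the measure $|\Ob'|dR$. For fixed $n$, the operator $T_n$ converges in norm as $h\to0$. The limit has spectrum $\{\frac12,0\}$ on functions with mean zero on each annulus. On functions with constant values $(\xi_1,\xi_2)$ it is the matrix
\begin{align*}
\frac1{4n}\begin{pmatrix}2n-3&3^{-n/2}\\-3^{1-n/2}&1\end{pmatrix}.
\end{align*}
The discriminant is a positive multiple of $(2n-4)^2-12\cdot3^{-n}$, which is negative only for $n=2$. In that case the eigenvalues are $\frac18(1\pm i/\sqrt3)$. This proves (2) for small $h$, with $\lambda$ close to $\frac1{4\sqrt3}-\frac i4$.

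Let $\xi$ correspond to $f$. The operator $T_2$ is symmetric for the bilinear form $\int\xi\tilde\xi\,\Ob'dR$. So $\fp$ is a nonzero multiple of the pairing of the second angular mode with $\xi$. It follows that both quantities in (3) are nonzero multiples of $\int\xi R^2\Ob'dR$. As $h\to0$ this integral tends to $\frac38(\xi_2-\xi_1)$. The limit is not zero, since an eigenvector of a real matrix for a non-real eigenvalue cannot be a multiple of $(1,1)$.
\end{proof}

We fix $\Ob$ from now on. The next lemma follows the idea of \cite{BGS} that high norms grow no faster than low ones when the steady flow has no exponential stretching.

\begin{lem}\label{energy}
Let $k\in\{3,4\}$ and $\kappa>0$. There is a norm $|\cdot|_k$, equivalent to the $H^k$ norm on functions supported in $B_2$, with the following property. If $\rho$ is supported in $B_2$, $\nabla\cdot W=0$ and $\partial_\tau\rho=L\rho-W\cdot\nabla\rho+F$, then
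\begin{align*}
\tfrac d{d\tau}|\rho|_k\le\bigl(\kappa+C_\kappa\|W\|_{H^k(B_3)}\bigr)|\rho|_k+C_\kappa\|\rho\|_2+C_\kappa\|F\|_{H^k}.
\end{align*}
\end{lem}

\begin{proof}
Let $N_i=\|\nabla^{k-i}\partial_\theta^i\rho\|_2$ and $|\rho|_k^2=\sum_{i=0}^kM^{2i}N_i^2$. The operator $\cK\Ob\cdot\nabla=w\partial_\theta$ commutes with $\partial_\theta$. Its commutator with $\nabla$ is $(\nabla w)\partial_\theta$ plus a rotation of the gradient, and the rotation drops out of the energy identity. The term $\cK\rho\cdot\nabla\Ob$ gains one derivative. So $L$ contributes at most $CN_{i+1}+C\|\rho\|_{H^{k-1}}$ to $N_i'$, where $N_{k+1}=0$. Take $M$ large and interpolate $H^{k-1}$ between $L^2$ and $H^k$. The term with $W$ is handled by the standard commutator estimate.
\end{proof}

We now bend the vortex into a ring. For $P=(P_z,P_r)$ near $P_0=(1,1)$ in the $(z,r)$ half-plane, define $Y$ by
\begin{align*}
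z=P_z+\sigma P_r^{-1/2}Y_1,\qquad r^2/2=P_r^2/2+\sigma P_r^{1/2}Y_2 .
\end{align*}
A function $\Omega(Y)$ then defines an axisymmetric function $\Omega^P$ on $\R^3$. For a velocity $b$, let $b^\circ(P)$ be the traceless part of the matrix $\partial(b^z,b^r)/\partial(z,r)$ at $P$. For the field $H$ in \eqref{far}, the matrix $H^\circ(P_0)$ is symmetric. It is not zero, because $\partial_r\partial_z^3|x|^{-1}=15rz(4z^2-3r^2)|x|^{-9}$.

\begin{lem}\label{ring}
Suppose that $\Omega^P$ is transported by $\B\Omega^P+b$, with $\nabla\cdot b=0$, and that $P$ moves with velocity $b(P)$. Then
\begin{align}\label{ringeq}
\partial_\tau\Omega+(\cK_P\Omega+\mathcal D_Pb)\cdot\nabla\Omega=0 .
\end{align}
The operators $\cK_P$ and $\mathcal D_P$ are linear, produce divergence-free fields, and satisfy the following as $\sigma\to0$.
\begin{enumerate}
\item For fixed $k$ and $R$, the operator $\cK_P-P_r\cK$ and its $P$-derivative have norm $O(\sigma|\log\sigma|)$ from $H^k$ functions supported in $B_2$ to $H^k(B_R)$.
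\item $\mathcal D_Pb=b^\circ(P)Y+O(\sigma\|b\|_{C^6})$ in $C^4(B_3)$, and $\|\partial_P\mathcal D_Pb\|_{C^3(B_3)}\lesssim\|b\|_{C^6}$.
\item The quadratic form $\cT_P(\Omega)=\sigma^{-4}\int\Omega^P\,\B\Omega^P\cdot\nabla(r^2z)\,dx$ on $L^2_0$ has $P$-derivative $O(|\log\sigma|)$. With $V=\cK\Omega$, uniformly on bounded subsets of $L^2_0$,
\begin{align*}
\sigma^{-4}\|\B\Omega^{P_0}\|_2^2\to2\pi\|V\|_2^2,\qquad\cT_{P_0}(\Omega)\to\cT(\Omega):=2\pi\int(2V_1^2-V_2^2)\,dY .
\end{align*}
\item The derivative $\fl$ of $\cT$ at $\Ob$ satisfies $\fl(f)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $Y\mapsto X$ is affine with Jacobian $\sigma^2$. This gives \eqref{ringeq} with $\cK_P\Omega=\int\nabla_Y^\perp\mathcal G\,\Omega\,dY'$. Put $h=Y-Y'$. In \eqref{green} we have $d=\sigma^2P_r^{-3}(|h|^2+\sigma\sum c_{il}h_ih_l)$ and $\sqrt{rr'}h_1(d)=\frac{P_r}{4\pi}+\sigma c$, where $c$ and $c_{il}$ are uniformly smooth in $(P,Y,Y')$. So the kernel of $\cK_P-P_r\cK$ is $O(\sigma|\log\sigma|/|h|)$, together with its derivatives in $P$ and $Y$ at fixed $h$. Young's inequality gives (1).

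Differentiating the definition of $Y$ along $b$, we find
\begin{align*}
(\mathcal D_Pb)_1&=\sigma^{-1}P_r^{1/2}\bigl(b^z-b^z(P)\bigr)+\frac{b^r(P)}{2P_r}Y_1,\\
(\mathcal D_Pb)_2&=\sigma^{-1}P_r^{-1/2}\bigl(rb^r-P_rb^r(P)\bigr)-\frac{b^r(P)}{2P_r}Y_2 .
\end{align*}
Taylor's formula and $\partial_zb^z+\partial_rb^r=-b^r/r$ give (2).

We have $\cT_P=2\pi\sigma^{-2}\int\Omega\,\cK_P\Omega\cdot\nabla_Y(r^2z)\,dY$, and $\nabla_Y(r^2z)=\sigma c(P)+2\sigma^2(Y_2,Y_1)$ for a smooth vector $c(P)$. Since $\int\Omega\,\cK\Omega=0$, part (1) bounds $\partial_P\cT_P$. The first limit in (3) follows from $\|\B\Omega^{P_0}\|_2^2=-2\pi\sigma^4\iint\mathcal G\,\Omega\,\Omega$, in which additive constants in $\mathcal G$ drop out. By (1), $\sigma^{-1}\B\Omega^{P_0}$ tends to $V$ in $L^2(|Y|<R)$ for each $R$. The first limit then shows that the region $|Y|>R$ carries little energy when $R$ is large. The second limit now follows from \eqref{mom}.

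Finally, $\cT(\Omega)=\pi\|V\|_2^2+3\pi\int\Omega V\cdot\nabla(Y_1Y_2)$. The derivative of the first term at $\Ob$ vanishes on the second angular mode. Hence $\fl(f)=3\pi\int Y_1Y_2Lf=3\pi\lambda\int Y_1Y_2f\ne0$.
\end{proof}

\section{The cascade}

In this section $C$ denotes absolute constants. The constants in $\lesssim$ and $O(\cdot)$ may depend on $Q$ and $\eta$, and $o(1)$ refers to $\Lambda\to\infty$. Let $N\geq j_0$ be odd. The rings have the odd indices $j_0\le n\le N$, and $Q_n=0$ for odd $n<j_0$.

Put $c=\sigma^4\Lambda^{-10}$ and $\mathfrak h=-\fp(H^\circ(P_0)Y\cdot\nabla\Ob)\ne0$. We define $K$ by requiring that
\begin{align}\label{Kdef}
\vartheta:=\frac{m\,\mathfrak h\,\fl(f)}{2\lambda^2\eta}\,c\,e^{\lambda K\eta/m}\qquad\text{has modulus }2 .
\end{align}
Then $ce^{\lambda_0K\eta/m}\le C\eta\le1$ and $|\log\sigma|\lesssim K\lesssim\log\Lambda$. So powers of $K$ are negligible against powers of $\beta$. Note also that $\Lambda^{-1}\le\beta\sigma^4$. Ring $n$ is followed in its own time $\tau=A_nt$. We set
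\begin{align*}
t_n=K/A_n,\quad K'=\tfrac12(K+K/m),\quad E(\tau)=\min\{1,e^{\lambda_0(\tau-K)}\},\quad E_n(t)=E(A_nt).
\end{align*}
By \eqref{Kdef}, $E(K')\le\Lambda^{-5}$. Moreover $E_{n+2k}/E_n\le e^{\lambda_0K(1-m^{-k})}\le c^{-1-(k-1)/m}$ for $k\ge1$, and $\Lambda^{-10}c^{-1/m}\le\sigma^{11}$. Hence
\begin{align}\label{env}
\sigma^4\Lambda^{-10k}A_{n+2k}E_{n+2k}\lesssim\sigma^{2(k-1)}A_nE_n,\qquad k\ge1 .
\end{align}

\subsection{The reference solution}
Consider an admissible solution. Let $Z_j(t)$ be the trajectory of the origin under $u_{<j}=\sum_{-1\le i<j}u_i$. We say that $j$ is \emph{frozen} at time $t$ if $0\le\nu_jt\le4K\beta$. In that case Step 1 of Proposition \ref{comp} gives $a_j=O(K\beta)$ and $|Z_j-Z|\lesssim K\beta\ell_j$. It also shows that $g_{>j}=\sum_{i>j}g_i$ is supported within $O(\ell_{j+1})$ of $Z$.

Fix an annulus $\cA=\{\frac14\le|x|\le R_0\}$ with $\Sigma$ in its interior. The field which the other components exert on component $j$, in the frame of $Z_j$, is
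\begin{align*}
b_j(t,x)=\ell_j^{-1}\bigl[(u-u_j)(t,Z_j+\ell_jx)-Z_j'\bigr].
\end{align*}
For frozen $j$, \eqref{uj} and harmonicity give
\begin{align}\label{bj}
b_j=S\diag(-1,-1,2)x+O(\nu_j/\Lambda)\quad\text{in }C^6(\cA),\qquad S=S(t)=O(\nu_j).
\end{align}
For a ring we write $g_n(t,Z_n+\ell_nx)=A_n\ell_n^{-1}\Omega_n(\tau)^{P_n(\tau)}(x)$, with $P_n(0)=P_0$. Lemma \ref{ring} applies with $b=\hat b_n:=b_n/A_n$. For $\tau\le mK$ we have $\hat b_n=O(\beta)$ and $|P_n-P_0|\lesssim K\beta$, whatever the other rings do.

Fix $\kappa=\kappa(\eta)>0$ such that $e^{3\kappa K}\le\beta^{-1/4}$ for large $\Lambda$. Let $\mathcal Y$ be the set of tuples $y=(y_n)$ of real functions in the range of $\Pi_\kappa$ with $\|y_n\|_{H^4}\le\beta^{3/4}$. This set is compact and convex. Given $y\in\mathcal Y$, we take $\Omega_n(0)=\Ob+y_n$.

\begin{lem}[Quiet rings]\label{quiet}
There is a map $\Phi(y,v)\in\mathcal Y$, continuous in $y\in\mathcal Y$ and in the exterior field $v$ with $|v|\le\beta$, with the following property. If $\Phi(y,v)=y$, then for every ring and $0\le\tau\le K$,
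\begin{align}\label{quiet1}
\supp\Omega_n\subset B_2,\qquad\|\Omega_n-\Ob\|_{H^4}\le\beta^{1/2},\qquad\Bigl|\int Y\Omega_n\,dY\Bigr|\lesssim K^2\sigma .
\end{align}
\end{lem}

\begin{proof}
Let $\rho=\Omega_n-\Ob$ and $\Theta(\tau)=\beta^{-1/2}\sup_{[0,\tau]}\|\rho\|_{H^4}$. We have $\partial_\tau\rho=L\rho+F_n$, where
\begin{align*}
F_n=-(\cK\rho+W_1)\cdot\nabla\rho-W_1\cdot\nabla\Ob,\qquad W_1=(\cK_{P_n}-\cK)\Omega_n+\mathcal D_{P_n}\hat b_n .
\end{align*}
As long as $\Theta\le1$ and $\tau\le K$, Lemma \ref{ring} gives $\|W_1\|_{H^4(B_3)}+\|F_n\|_2\lesssim K\beta$. During this time the support stays in $B_2$, since the radial velocity in $Y$ is $O(\beta^{1/2})$.

Let $0\le\chi\le1$ be continuous, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Define
\begin{align*}
\Phi_n(y,v)=-\int_0^K\chi(\Theta)\,e^{-\tau L}\Pi_\kappa F_n\,d\tau=O(K^2\beta).
\end{align*}
Suppose that $\Phi(y,v)=y$. While $\Theta\le\frac12$, Duhamel's formula gives
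\begin{align*}
\Pi_\kappa\rho(\tau)=-\int_\tau^K\chi(\Theta)e^{(\tau-\tau')L}\Pi_\kappa F_n\,d\tau' .
\end{align*}
So $\|\rho\|_2\lesssim K^2\beta e^{\kappa K}$ by Lemma \ref{vortex}. Lemma \ref{energy} then gives $\|\rho\|_{H^4}\lesssim K^3\beta e^{3\kappa K}=o(\beta^{1/2})$. Hence $\Theta<\frac12$ on all of $[0,K]$.

The first moments vanish at $\tau=0$. By Lemma \ref{ring} and $\int\Omega_n\cK\Omega_n=0$, their derivative is $O(K\sigma)+O(\beta)|\int Y\Omega_n|$. This proves the last bound.
\end{proof}

\subsection{Comparison with a second solution}
Fix a \emph{reference solution}, that is, one with $\Phi(y,v)=y$. For $\zeta\in\mathbb C$ with $|\zeta|\le\delta$, consider a second admissible solution, marked by tildes. Its data are the same except that
\begin{align}\label{seed}
\tilde\Omega_N(0)=\Omega_N(0)+\Re(\vartheta\zeta e^{-\lambda K}f).
\end{align}
Its exterior field $\tilde v$ may differ from $v$. We only assume $|v|,|\tilde v|\le\beta_0$, with $\beta_0\le\beta$ fixed below.

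In the rest of this section $\Delta$ denotes the difference between the two solutions, each quantity being computed in its own frame. Put
\begin{align*}
\fm_n(\tau)=\sigma^{-4}\Delta\int r^2z\,\Omega_n^{P_n}dx,\qquad\zeta_n=e^{\lambda(K-K')}\fp\bigl(\Delta\Omega_n(K')\bigr),
\end{align*}
and set $\fm_{N+2}=0$, $\zeta_{N+2}=\zeta$. Thus $\fm_n$ is the signal emitted by ring $n$, and $\zeta_n$ is the amplitude of its unstable mode.

In the next two lemmas we fix $T\le t_{j_0}$ and assume, for every ring,
\begin{gather}
\|\Delta\hat b_n\|_{C^6(\cA)}\le\Upsilon_n:=K^2cE_{n+2}+\beta^{1/4}E_n\quad\text{for }t\le\min(T,t_n),\label{H1}\\
|\zeta_n|\le\delta\quad\text{if }A_nT>K'.\label{H2}
\end{gather}

\begin{lem}[Response of one ring]\label{resp}
If $\delta$ is small, the following hold for $\tau\le A_nT$.
\begin{enumerate}
\item For $\tau\le K$: $\supp\tilde\Omega_n\subset B_2$ and $\|\Delta\Omega_n\|_{H^3}+|\Delta P_n|+|\fm_n|\lesssim K^CE$.
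\item For $K'<\tau\le K$: $\bigl|\fm_n-\Re(\zeta_n\lambda^{-1}\fl(f)e^{\lambda(\tau-K)})\bigr|\le C\delta^2E$.
\item For $K\le\tau\le mK$: $|\fm_n|\le C(1+\tau-K)$.
\item If $A_nT\ge K'$, then
\begin{align*}
\zeta_n=e^{\lambda K}\fp(\Delta\Omega_n(0))-\int_0^{K'}e^{\lambda(K-\tau)}\fp\bigl((\Delta\hat b_n)^\circ(P_0)Y\cdot\nabla\Ob\bigr)d\tau+o(1).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $n$, and write $\rho=\Delta\Omega$ and $d=\|\rho\|_{H^3}$. Since $\Upsilon$ is nondecreasing, the equation for $P$ gives $|\Delta P|\lesssim K\Upsilon$.

Subtract the two equations \eqref{ringeq}. By Lemma \ref{ring} and \eqref{quiet1}, as long as $\supp\tilde\Omega\subset B_2$,
\begin{equation}\label{diff}
\begin{gathered}
\partial_\tau\rho=L\rho-W\cdot\nabla\rho-(\Delta\hat b)^\circ(P_0)Y\cdot\nabla\Ob+F,\\
\|W\|_{H^3(B_3)}\le Cd+O(\beta^{1/2}),\qquad\|F\|_{H^3}\lesssim\beta^{1/2}(d+K\Upsilon).
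\end{gathered}
\end{equation}
The term $\Delta P_r\,\cK\Omega\cdot\nabla\Omega$ is part of $F$ because $\cK\Ob\cdot\nabla\Ob=0$. The bounds below give $\int\|W\|_\infty d\tau\le C\delta+o(1)$, so the condition on the support persists. We use Lemma \ref{energy} with $k=3$ and $\kappa=\lambda_0/2$. By Lemma \ref{vortex}, $\|e^{\tau L}\|\le Ce^{\lambda_0\tau}$. On the spectral complement of $\{\lambda,\bar\lambda\}$ we have $\|e^{\tau L}\|\le Ce^{(\lambda_0-2a)\tau}$, for some absolute $0<a<\lambda_0/8$.

\texttt{Step 1}. The interval $\tau\le K'$. Let $M=\sup d/E$. While $d\le\beta$, Duhamel's formula gives $\|\rho\|_2\lesssim(K^3+K\beta^{1/2}M)E$. Lemma \ref{energy} gives the same bound for $d$. So $d\lesssim K^3E\le K^3\Lambda^{-5}$, and the condition $d\le\beta$ persists. In particular $\|W\cdot\nabla\rho\|_2+\|F\|_2\lesssim\beta^{1/3}E$. Applying $\fp$ to \eqref{diff} proves (4).

Let $\varpi$ denote any function of the form $K^C(e^{-a(\tau-K/m)_+}+\beta^{1/4})$. Note that $\varpi=o(1)$ for $\tau\ge K'$. Since $c\le e^{-\lambda_0(K-K/m)}$, we have $\Upsilon\le\varpi E$.

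Suppose that $A_nT>K'$. We integrate the equation for $\fp(\rho)$ backwards from $K'$, and the equation for the complementary part forwards from $0$. Then we apply Lemma \ref{energy} again. This gives, for $\tau\le K'$,
\begin{align*}
\|\rho-\Re(\zeta_ne^{\lambda(\tau-K)}f)\|_2\le\varpi E,\qquad d\le(C\delta+\varpi)E .
\end{align*}

\texttt{Step 2}. The interval $K'\le\tau\le K$. While $d\le C_1\delta E$, Duhamel's formula from $K'$ gives
\begin{align*}
\|\rho-\Re(\zeta_ne^{\lambda(\tau-K)}f)\|_2\le(CC_1^2\delta^2+o(1))E .
\end{align*}
If $C_1\delta$ is small, Lemma \ref{energy} then gives $d\le(C\delta+CC_1^2\delta^2+o(1))E$. This improves the assumption when $C_1$ is a large absolute constant and $\delta$ is small.

\texttt{Step 3}. The moment. We have
\begin{align}\label{mprime}
\fm'=\Delta\cT_P(\Omega)+\sigma^{-4}\Delta\int\Omega^P\,\hat b\cdot\nabla(r^2z)\,dx .
\end{align}
The linear field in \eqref{bj} annihilates $r^2z$. So changing $(\Omega,P)$ in the last term costs $O(\sigma^{-4}\Lambda^{-1}(d+|\Delta P|))$. Changing $\hat b$, with the reference $(\Omega,P)$ fixed, costs $O(K^2\Upsilon)$. Indeed $\Omega$ has mean zero and its first moments obey \eqref{quiet1}. By Lemma \ref{ring}(3),
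\begin{align*}
|\fm'-\fl(\rho)|\le Cd^2+o(1)d+O(K^2\Upsilon).
\end{align*}
Also $|\fm(0)|\le CE(0)$, since $f$ has mean zero and vanishing first moments. Integration, with Steps 1 and 2, proves (1) and (2).

For (3) we treat each solution separately. Let $w=\B\Omega^P$. Then $\frac d{d\tau}\|w\|_2^2=2\int\hat b\cdot((\nabla\times w)\times w)\,dx$. By \eqref{bj}, and integration by parts in the linear part, this is $O(\beta\|w\|_2^2+\Lambda^{-1})$. Hence $\|w\|_2^2\le C\sigma^4$ for $\tau\le mK$. Now \eqref{mom} and \eqref{mprime} give $|\fm'|\le C$.
\end{proof}

\begin{lem}[Transmission through the layers]\label{trans}
There is $\beta_0>0$, independent of $N$, such that for every ring and $t\le\min(T,t_n)$,
\begin{align*}
\|\Delta\hat b_n(t)-mc\,\fm_{n+2}(A_{n+2}t)H\|_{C^6(\cA)}\lesssim K^C\beta E_n(t).
\end{align*}
\end{lem}

\begin{proof}
Here $i,j$ may be half-integers. Put $G_{ij}=\min\{1,(\ell_i/\ell_j)^5\}$ and
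\begin{align*}
W_j(t)=\sum_{n\ge j_0,\ n\text{ odd}}A_nE_n(t)\min\{\sigma^2,\sigma^4(\ell_n/\ell_j)^5\}.
\end{align*}
Then $W_j$ is nondecreasing in $t$, and $G_{ij}W_i\le W_j$. By \eqref{env}, $W_n\lesssim A_nE_n$ for every ring $n$. The terms of $W_n$ other than that of index $n+2$ add up to $O(\sigma^2A_nE_n)$. We take $\beta_0=\beta\min\{1,W_{-1}(0)\}$.

Let $J=J(t)$ be the first ring with $t_J<t$, and $J=N+2$ if there is none. This index is nonincreasing in $t$. All $j\le J+1$ are frozen, and $E_J=1$ if $J\le N$. We treat $g_{>J}$ as a single component with center $Z_{J+1}$.

Let $I_j=\int r^2g_{>j}\,dx$. For integers $0\le j\le J$ define
\begin{align*}
e_j=\ell_j^{-4}|\Delta I_j|+1_{j\text{ even}}\,\ell_j\|\Delta[g_j(Z_j+\cdot)]\|_\infty,\qquad e_{j+1/2}=\nu_j\ell_j^{-1}|\Delta(Z_{j+1}-Z_j)| .
\end{align*}
These quantities vanish at $t=0$. Let $\Theta<\infty$ be the supremum of $e_i/(\nu_itW_i)$ over $0<t\le T$ and $i\le J(t)+\frac12$. Since $\sum_i\nu_it\lesssim K\beta$,
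\begin{align}\label{aux}
\sum_iG_{ij}e_i\lesssim\Theta K\beta W_j .
\end{align}
We write $\Theta'=K^C+\Theta K\beta$, and we shall prove that $\Theta\lesssim\Theta'$.

\texttt{Step 1}. Outer components. For integers $j\le J+1$ and $k\le6$ we claim that
\begin{align}\label{outer}
\ell_{j-1}^k\bigl|\Delta[\nabla^{k+1}u_{<j}(Z_j+x)]\bigr|\lesssim\Theta'W_{j-1/2},\qquad|x|\le\ell_{j-1}/8 .
\end{align}
Let $i<j$, and consider $\ell_i^{-1}\Delta[u_i(Z_i+\ell_i\cdot)]$ with its derivatives on $\{|x|\le\frac14\}$. For a layer it is $O(e_i)$. For a ring it is $O(K^C\sigma^2A_iE_i)$. This follows from Lemma \ref{resp}(1) if $i<J$, and from the volume of the support if $i=J$. The exterior fields contribute $O(\beta_0)$.

Passing from the center $Z_i$ to $Z_j$ costs $O(\nu_i\ell_i^{-1})\sum_{i\le l<j}|\Delta(Z_{l+1}-Z_l)|$. Summed over $i$, this is $O(\sum_{l<j}e_{l+1/2})$. The claim follows from \eqref{aux}.

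\texttt{Step 2}. Inner components. Let $j\le J$, and let $\varphi$ be axisymmetric with $|\nabla^k\varphi|\lesssim\ell_j^{-k}$ for $k\le3$ and $|x|\le\ell_j/8$. Put $\varphi_j=\varphi(\cdot-Z_j)$. We claim that
\begin{align}\label{inner}
\ell_j^{-4}\Bigl|\Delta\int r^2\varphi_jg_{>j}\,dx\Bigr|\lesssim\Theta'W_j .
\end{align}
First we change the vectors $Z_{l+1}-Z_l$, $j\le l\le J$, keeping each component fixed in its own frame. The $l$-th change translates $g_{>l}$ rigidly, and $\int r^2|g_{>l}|\lesssim\beta^{-1}\nu_l\ell_{l+1}^4$. So it contributes $O(\beta^{-1}\Lambda^{-4}G_{lj}e_{l+1/2})$, which is $O(G_{l+1/2,j}e_{l+1/2})$.

We may now assume that the centers agree. Summation by parts gives
\begin{align*}
\int r^2\varphi_jg_{>j}={}&I_j\varphi_j(Z_{j+1})+\sum_{j<i\le J}I_i\bigl(\varphi_j(Z_{i+1})-\varphi_j(Z_i)\bigr)\\
&+\sum_{j<i\le J}\int r^2\bigl(\varphi_j-\varphi_j(Z_i)\bigr)g_i+\int r^2\bigl(\varphi_j-\varphi_j(Z_{J+1})\bigr)g_{>J}.
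\end{align*}
Take differences and divide by $\ell_j^4$. The terms with $I_i$ and the layers contribute $O(G_{ij}e_i)$. The last term vanishes if $J\ge N$. Otherwise it is $O(\Lambda^{-5}A_JG_{Jj})=O(\beta W_j)$ for each solution. For a ring $i$, we expand $\varphi_j$ at $Z_i$ and get
\begin{align}\label{lead}
\ell_j\partial_z\varphi_j(Z_i)\,\sigma^4A_iG_{ij}\,\fm_i+O(K^C\Lambda^{-1}A_iE_iG_{ij}).
\end{align}
The remainder is estimated by Lemma \ref{resp}(1) if $i<J$, and for each solution separately if $i=J$. In both cases $|\fm_i|\lesssim K^CE_i$. This proves \eqref{inner}.

\texttt{Step 3}. Evolution of the $e_i$. By \eqref{far}, \eqref{outer} and \eqref{inner}, $\|\Delta b_j\|_{C^6(\cA)}\lesssim\Theta'W_j$ for $j\le J$. For a frozen layer $\|\nabla g_j\|_\infty\lesssim\nu_j\ell_j^{-2}$, by the proof of Lemma \ref{reg}. The transport equation and \eqref{sup} then show that the second part of $e_j$ grows at a rate $O(\nu_j(e_j+\Theta'W_j))$.

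Next,
\begin{align*}
(Z_{j+1}-Z_j)'=u_j(Z_{j+1})+u_{<j}(Z_{j+1})-u_{<j}(Z_j).
\end{align*}
By the bounds in Step 1, $e_{j+1/2}$ grows at a rate $O(\nu_j\Theta'W_{j+1/2})$.

Finally, by \eqref{mom}, $I_j'=2\int r^2\,(u^r_{<j+1}/r)\,g_{>j}\,dx$. To change $g_{>j}$ we use \eqref{inner}, with $\varphi_j=u^r_{<j+1}/(\nu_jr)$. To change the velocity we use \eqref{outer} at the index $j+1$. This gives
\begin{align*}
\ell_j^{-4}|\Delta I_j'|\lesssim\nu_j\Theta'\bigl(W_j+\beta^{-1}\Lambda^{-4}W_{j+1/2}\bigr)\lesssim\nu_j\Theta'W_j .
\end{align*}
Integrating in time and using \eqref{aux}, we get $\Theta\lesssim\Theta'$. Hence $\Theta\lesssim K^C$.

\texttt{Step 4}. Let $j=n$ be a ring with $t\le t_n$, and go through Steps 1 and 2 again. The terms in \eqref{aux}, the exterior fields, the component $g_{>J}$ and the remainders in \eqref{lead} contribute $O(K^C\beta W_n)$ to $\Delta b_n$. The rings other than $n+2$ contribute $O(K^C\sigma^2A_nE_n)$. By \eqref{far} and \eqref{lead}, the remaining term is $A_{n+2}\,c\,\fm_{n+2}\,H(x-(Z_{n+2}-Z_n)/\ell_n)$. The shift in its argument is $O(K\beta)$, and the lemma follows.
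\end{proof}

\begin{prop}[The cascade]\label{cascade}
Suppose that $\tilde v$ depends continuously on $\zeta$. For every $\zeta_*$ with $|\zeta_*|<\delta$ there is $\zeta$ with $|\zeta|<\delta$ such that $\zeta_{j_0}=\zeta_*$.
\end{prop}

\begin{proof}
We claim that, for every ring $n$,
\begin{align}\label{rec}
|\zeta_i|\le\delta\ \text{ for all odd }i\in(n,N+2]\quad\Longrightarrow\quad|\zeta_n-\vartheta\zeta_{n+2}|\le\delta/2 .
\end{align}
Under this hypothesis \eqref{H2} holds for all $T\le K'/A_n$. We first verify \eqref{H1} for these $T$. Let $i$ be any ring and $t\le t_i$. If $A_{i+2}t>K'$, Lemma \ref{resp} gives $|\fm_{i+2}|\le CKE_{i+2}$. If $A_{i+2}t\le K'$, it gives
\begin{align*}
c|\fm_{i+2}|\lesssim K^CE(K')^{\eta/m}E_i\le\beta E_i .
\end{align*}
In both cases Lemma \ref{trans} improves \eqref{H1} by a factor $o(1)$. At $T=0$ the conclusions of Lemma \ref{resp} are immediate from \eqref{seed}, and Lemma \ref{trans} uses nothing else. So \eqref{H1} holds up to $T=K'/A_n$ by continuity.

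For $n=N$, Lemmas \ref{resp}(4) and \ref{trans} give $\zeta_N=\vartheta\zeta+o(1)$. For $n<N$ they give, after a change of variable,
\begin{align*}
\zeta_n=\mathfrak h\,c\,e^{\lambda K\eta/m}\int_0^{mK'}e^{\lambda(K-\tau)/m}\,\fm_{n+2}(\tau)\,d\tau+o(1).
\end{align*}
The factor in front has modulus at most $C\eta$. We split the integral and use Lemma \ref{resp}. The interval $[0,K']$ contributes $O(K^CE(K')^{\eta/m})=o(1)$. The interval $[K,mK']$ contributes at most $C$. On $[K',K]$ the error in Lemma \ref{resp}(2) contributes at most $C\delta^2/\eta$. The term with $e^{\bar\lambda(\tau-K)}$ contributes at most $C$, since $\lambda$ is not real. The remaining term is resonant:
\begin{align*}
\frac{\zeta_{n+2}\fl(f)}{2\lambda}\int_{K'}^Ke^{\lambda\eta(\tau-K)/m}d\tau=\frac{m\,\fl(f)}{2\lambda^2\eta}\zeta_{n+2}+o(1).
\end{align*}
By \eqref{Kdef}, $|\zeta_n-\vartheta\zeta_{n+2}|\le C(\eta+\delta^2)+o(1)$. This proves \eqref{rec} if $\delta$ is small and $\eta\le\delta^2$.

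Now let $U_{N+2}=\{|\zeta|<\delta\}$ and $U_n=\{\zeta\in U_{n+2}:|\zeta_n|<\delta\}$. The function $\zeta_n$ is continuous on $\overline{U_{n+2}}$. We show by downward induction that $|\zeta_n|=\delta$ on $\partial U_n$, and that $\deg(\zeta_n,U_n,\zeta_*)=1$ whenever $|\zeta_*|<\delta$. Both statements are clear for $n=N+2$.

Assume them for $n+2$. By \eqref{rec}, on $\partial U_{n+2}$ the segment from $\vartheta\zeta_{n+2}$ to $\zeta_n$ has modulus at least $3\delta/2$. Hence $\overline{U_n}\subset U_{n+2}$ and $\deg(\zeta_n,U_{n+2},\zeta_*)=1$. Excision completes the induction. Taking $n=j_0$ proves the proposition.
\end{proof}

\section{Passing to the limit and gluing the patches}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose the parameters so that Corollary \ref{small}, with $t_0=1$ and $\epsilon/2$, and Section 6 both apply. Take $v=\tilde v=0$. For each odd $N\ge j_0$, Brouwer's theorem and Lemma \ref{quiet} give a reference solution $u^N$ on $[-1,1]$. For $|\zeta_*|<\delta$, Proposition \ref{cascade} gives a second solution $u^{N,\zeta_*}$ with $\zeta_{j_0}=\zeta_*$. All of these are smooth admissible solutions of \eqref{euler}.

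By Lemma \ref{reg}, along a subsequence each component of $u^N$ converges with all its spatial derivatives, uniformly in time. By Corollary \ref{small}(1), $u^N\to u$ in $C([-1,1];H^s)$. For each $\zeta_*$, a further subsequence of $u^{N,\zeta_*}$ converges in the same sense on $[0,1]$, to a limit $u^{\zeta_*}$. The data of $u^N$ and $u^{N,\zeta_*}$ differ only in component $N$, so $u^{\zeta_*}(0)=u(0)$. We extend $u^{\zeta_*}$ by $u$ for $t\le0$.

The result is a weak solution with constant energy. Properties (1)--(3) follow from Corollary \ref{small}, from \eqref{data}, and from $A_j\to\infty$.

The limit $u^{\zeta_*}$ is smooth near the support of each of its components. It therefore determines these components by transport. It then determines $\tilde Z_{j_0}$, $\tilde P_{j_0}$ and $\tilde\Omega_{j_0}(K')$, which are the limits of the corresponding quantities for $u^{N,\zeta_*}$. So $\zeta_*$ can be recovered from $u^{\zeta_*}$ and $u$, and different parameters give different solutions. If two of them agreed at one time $t>0$, they would agree on $(0,1]$, by forward and backward uniqueness of Lipschitz finite energy solutions. This proves (4).
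\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $s'\in(s,5/2)$ and let $T_k=2^{-k}$ for $k\ge1$. Patch $0$ is the given vorticity, prescribed at time $0$. Patch $k\ge1$ is a configuration \eqref{data} with rings as in Section 6. It is centered at a point $z_k$ of the axis and prescribed at time $T_k$. We may assume $\epsilon\le1$.

\texttt{Step 1}. Choice of the parameters. All patches $k\ge1$ use the same $\gamma$ and $Q$. By \eqref{sup} and Corollary \ref{small}(1), a patch contained in $\{r\le R\}$ induces a velocity $O(R^{1/2})$. This bound uses only transported quantities. So there is $R_*$ such that every patch stays in $B(z_k,R_*)$ for $0\le t\le1$, under any exterior field bounded by $1$. We put $z_0=0$, $\Lambda_0=2R_*$ and $\beta_{0,0}=1$.

We choose the parameters $\eta_k$, $\Lambda_k\ge2R_*$, $j_{0,k}$, $\beta_{0,k}$ of patch $k$ by induction. First, Corollary \ref{small} should hold with $s'$, with $t_0=T_k$, and with $2^{-k-1}\epsilon$. Second, at time $T_k$ the vorticities of the finitely many patches $k'<k$ are bounded in a H\"older space and in $H^{s'-1}$. By the local theory there is $T_k'\in(T_k,2T_k)$ such that they remain bounded in these spaces on $[T_k,T_k']$, under any exterior fields bounded by $1$. We take $j_{0,k}$ so large that the time $t_{j_0}$ of patch $k$ is less than $T_k'-T_k$.

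At distance $d\ge2R_*$ from its center, patch $k$ induces a velocity $O(2^{-k}d^{-2})$. We choose the centers so far apart that, for each $k$, the other patches together induce at most $\beta_{0,k}/2$ on $B(z_k,2\Lambda_k)$ and stay away from this ball.

\texttt{Step 2}. The reference solution. Let $M\ge1$, and let $N\ge\max_{1\le k\le M}j_{0,k}$ be odd with $N\geq M$. Keep the patches $k\le M$, and truncate each patch $k\ge1$ at the index $N$. Consider the tuples consisting of $y^k\in\mathcal Y$ for $1\le k\le M$, and of continuous exterior fields $v^k$ on $[0,1]\times\overline{B(z_k,\Lambda_k)}$ with $|v^k|\le\beta_{0,k}$ for $0\le k\le M$. They form a closed convex set in the uniform norm.

Given such a tuple, solve \eqref{ext} for each patch separately, starting from its prescribed time. Replace $y^k$ by $\Phi(y^k,v^k)$, and replace $v^k$ by the velocity induced by the other patches. This map is continuous, and by Step 1 it sends the set into itself. The new fields are harmonic on larger balls and uniformly Lipschitz in time, so the image is relatively compact. Schauder's theorem gives a fixed point. The sum of its patches is a smooth solution of \eqref{euler}, and each patch $k\ge1$ is a reference solution in the sense of Section 6.

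Let $M\to\infty$ along a subsequence, as in the previous proof. By Corollary \ref{small} we obtain a solution $u\in C([0,1];H^s)$. Its datum $u_0$ satisfies (1).

\texttt{Step 3}. Branching at time $T_k$. Fix $k\ge1$. In the smooth solution of Step 2, change the last ring of patch $k$ at time $T_k$ according to \eqref{seed}, and solve \eqref{euler} on $[T_k,1]$. By Step 1 and a continuity argument, the field exerted on each patch $k'$ by the others stays below $\beta_{0,k'}$. It depends continuously on $\zeta$. So Proposition \ref{cascade} applies to patch $k$, and we can prescribe $\zeta_{j_0}=\zeta_*$ for any $|\zeta_*|<\delta$.

These solutions are uniformly bounded in $H^{s'}$ on $[T_k,T_k']$. Indeed the patches $k'\ge k$ are still admissible, and the patches $k'<k$ are controlled by the choice of $T_k'$. They are uniformly bounded in $H^1$ on $[T_k,1]$, since the energy and $\|g\|_2$ are conserved and $r\le R_*$ on the support of $g$. Hence a subsequence converges in $C([T_k,T_k'];H^s)$ and in $C([T_k,1];L^2_{loc})$. The limit is a weak solution with value $u(T_k)$ at time $T_k$. We extend it by $u$ on $[0,T_k]$.

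As before, $\zeta_*$ can be recovered from the restriction of this solution to $[0,T_k']$. We thus have a continuum of solutions with datum $u_0$ which are distinct in $C([0,T_k'];H^s)$. Since $T_k'\to0$, this proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022).

\bibitem{ABuC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{BC} J. Bang and A. Cheskidov, Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data, arXiv:2611.18151.

\bibitem{BGS} C. Bardos, Y. Guo and W. Strauss, Stable and unstable ideal plane flows, Chinese Ann. Math. Ser. B 23 (2002).

\bibitem{BL} J. Bourgain and D. Li, Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces, arXiv preprint, July 2013; see also Invent. Math. 201 (2015).

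\bibitem{BL2} J. Bourgain and D. Li, Strong illposedness of the incompressible Euler equation in integer $C^m$ spaces, Geom. Funct. Anal. 25 (2015).

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual and M. Solera, A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation, arXiv:2404.15995.

\bibitem{Ch} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.

\bibitem{Co} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655, arXiv:2611.10211.

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, arXiv:2308.12197.

\bibitem{Da} R. Danchin, Axisymmetric incompressible flows with bounded vorticity, Russian Math. Surveys 62 (2007).

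\bibitem{El} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, Ann. of Math. 194 (2021).

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, Ill-posedness for the incompressible Euler equations in critical Sobolev spaces, Ann. PDE 3 (2017).

\bibitem{EM} T. M. Elgindi and N. Masmoudi, $L^\infty$ ill-posedness for a class of equations arising in hydrodynamics, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem{EN} K.-J. Engel and R. Nagel, One-Parameter Semigroups for Linear Evolution Equations, Springer, 2000.

\bibitem{Fr} J. Franke, On the spaces $F^s_{pq}$ of Triebel--Lizorkin type: pointwise multipliers and spaces on domains, Math. Nachr. 125 (1986).

\bibitem{GS} T. Gallay and V. \v Sver\'ak, Remarks on the Cauchy problem for the axisymmetric Navier--Stokes equations, Confluentes Math. 7 (2015).

\bibitem{H1} T. Y. Hou, X. Qin, P. Song and W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.

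\bibitem{H2} T. Y. Hou, X. Qin, P. Song and W. Zhang, A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations, arXiv:2610.40552.

\bibitem{H3} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.

\bibitem{Is} P. Isett, A proof of Onsager's conjecture, Ann. of Math. 188 (2018).

\bibitem{KP} T. Kato and G. Ponce, Commutator estimates and the Euler and Navier--Stokes equations, Comm. Pure Appl. Math. 41 (1988).

\bibitem{Lo} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, Tellus 21 (1969).

\bibitem{MB} A. Majda and A. Bertozzi, Vorticity and Incompressible Flow, Cambridge University Press, 2002.

\bibitem{OA} OpenAI, Finite time blowup for the Euler equation, preprint, 2026.

\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang and Z. Zhang, Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity, arXiv:2605.19716.

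\bibitem{Sh} S. Shkoller, Incompressible Euler blowup below the $C^{1,\frac13}$ threshold, arXiv:2603.10945.

\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426, arXiv:1805.09440.

\bibitem{Yu} V. I. Yudovich, Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid, Math. Res. Lett. 2 (1995).

\end{thebibliography}

\end{document}
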